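# Convergence of the post-Minkowskian expansion for the Einstein equations with analytic data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the post-Minkowskian expansion of the Einstein equations in 3+1 dimensions converges, uniformly on the whole spacetime, for analytic asymptotically flat Cauchy data in vacuum or with a massless scalar field. The expansion is set up in a generalised harmonic gauge which depends on the data only through their mass. We study the hierarchy of linear wave equations solved by the coefficients, and derive geometric bounds that are uniform in time. It follows that the metric, the radiation fields at null infinity, and the radiated energy are convergent power series in the amplitude of the data. No symmetry is assumed. We show how to check the hypotheses for data built with the conformal method, and obtain a convergent expansion in Newton's constant for self-gravitating scalar waves.

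## 1. Introduction

Predicting the gravitational waves emitted by an isolated system is a central task of general relativity. Exact radiating solutions are scarce, and most analytical predictions rest on expansions about flat spacetime. The most basic one is the *post-Minkowskian* (PM) expansion, in powers of Newton's constant or of the amplitude of the field.

In this paper we ask whether this expansion converges. We consider the Einstein equations
$$
\operatorname{Ric}(g)=d\phi\otimes d\phi,\qquad \Box_g\phi=0, \tag{1.1}
$$
where $\phi$ is a massless scalar field, and vacuum is the case $\phi=0$. Informally, we are given asymptotically flat Cauchy data which depend on a parameter $\varepsilon$ and are trivial at $\varepsilon=0$, and we seek a solution of the form
$$
g=\eta+\sum_{n\ge1}\varepsilon^n h_n,\qquad \phi=\sum_{n\ge1}\varepsilon^n\phi_n . \tag{1.2}
$$
Once a gauge is fixed, each coefficient solves a linear wave equation on Minkowski space, forced by the preceding ones.

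In the gravitational-wave literature (1.2) is handled as a formal series [5]. Damour and Schmidt [10] gave conditions under which such series are asymptotic to exact solutions, and Rendall [23] examined convergent and divergent cases. The question has recently been raised again [9, 24], and the series has been summed to all orders for the Schwarzschild and Reissner–Nordström metrics [8, 6]. These metrics are static and do not radiate.

For radiating solutions, two lines of work come close. Firstly, stability theorems for Minkowski space produce global solutions and describe their asymptotics [7, 17, 15, 12, 22]. They do not control the growth of $h_n$ with $n$. Secondly, analyticity is known to propagate for quasilinear hyperbolic equations [1, 14]. This applies on compact regions, with a radius that depends on the region, and so gives no information on the waves reaching infinity. To our knowledge, no convergence theorem up to null infinity is available for radiating, asymptotically flat Cauchy data.

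Such a theorem is the main contribution of this paper (Theorem 5.5). For analytic data with the fall-off of [7], we find $\varepsilon_0>0$ such that
$$
|h_n|+|\phi_n|\le C\varepsilon_0^{-n}(1+|t|+|x|)^{-9/10}\qquad\text{on }\mathbb R^4,
$$
together with similar bounds on all derivatives and on the radiation fields. The sum of the series is the maximal development of the data. The proof does not invoke a nonlinear stability theorem.

The difficulty is that every order of the expansion costs one spacetime derivative. Equivalently, (1.1) is not hyperbolic for complex $\varepsilon$. As in abstract Cauchy–Kovalevskaya theorems [21], we pay for this loss with a radius of analyticity that shrinks in time. As in Landau damping [3], the radius stays positive if the loss comes with an integrable coefficient. Recursive bounds on parametric derivatives are also used in [2] for nonlocal evolution equations, where a time-uniform radius comes from contractivity of the linear flow.

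In harmonic gauge the relevant coefficient is of size $M/t$, where $M$ is the mass, and is not integrable. We remove it with an analytic gauge source function [11], in the spirit of the radiative coordinates of Blanchet [4] and the mass-adapted coordinates of [15, 12]. The remaining non-integrable term loses no derivative, and we treat it with the weak null structure of Lindblad and Rodnianski [16, 17]. Our weighted energy, our use of the gauge condition, and our integration along outgoing rays are adapted from their work.

We fix notation in Section 2 and state the hypothesis on the data in Section 3. The PM scheme is defined in Section 4 and analysed in Section 5. Section 6 discusses the scope of the result, and Section 7 concludes. Some proofs are deferred to the appendices.

## 2. Notation

We write $z=(t,x)\in\mathbb R^{1+3}$, $r=|x|$, $\omega=x/r$, and $\langle x\rangle=(1+x\cdot x)^{1/2}$. We set $\eta=-dt^2+dx^2$, $e=dt^2+dx^2$, and $\Box=-\partial_t^2+\Delta$. Indices are raised with $\eta$, except in the inverse metric $g^{\alpha\beta}$ and the Christoffel symbols $\Gamma^\lambda_{\mu\nu}$.

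The symbol $|\cdot|$ is the Euclidean norm of Cartesian components. We use $\|\cdot\|$ for the $L^2(\mathbb R^3)$ norm at fixed $t$, and $\|\cdot\|_\omega$ for the $L^2(S^2)$ norm at fixed $(t,r)$. Constants in $\lesssim$ and $O(\cdot)$ never depend on the point, the order $n$, or the number of derivatives $k$.

For $r>0$ let $L=\partial_t+\partial_r$, $\underline L=\partial_t-\partial_r$, and $\ell=dt-dr$. Let $\bar\partial$ collect $L$ and the angular gradient, so that
$$
\partial_\mu f=\ell_\mu\partial_tf+O(|\bar\partial f|). \tag{2.1}
$$
For a symmetric tensor $h$ we put $h_{LL}=h(L,L)$ and $(Dh)_\nu=\partial^\mu h_{\mu\nu}-\frac12\partial_\nu\operatorname{tr}h$. We denote by $\Pi h$ the orthogonal projection of $h$ onto the tangent planes of the spheres of constant $(t,r)$. The unknown is the pair $U=(h,\phi)$, with $h=g-\eta$, and we set $\Pi U=(\Pi h,\phi)$.

For $t\ge0$ we use the weights
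$$
T=1+t,\qquad s=1+t+r,\qquad q=1+|t-r|,\qquad 
(m,W)=\begin{cases}(q^{1/2},\,1)& r\le t,\\ (1,\,q^{3/4})& r\ge t,\end{cases}
$$
and we set
$$
\kappa=\tfrac1{32},\qquad P=s^{-1+\kappa}m\,q^{-1},\qquad \theta=(q/s)^{4\kappa}.
$$
Inspection gives
$$
q/s\le\theta\le1,\qquad qP\le\theta,\qquad WP\theta\le T^{-1-3\kappa},\qquad WP(q/s)^\kappa\le T^{-1}. \tag{2.2}
$$
The *outer region* is $\mathcal O=\{t\ge 0,\ r\ge T/2\}$. In $\mathcal O$ we have $s\le3r$, and where $r\le T/2$ we have $s\le3q$.

Let $Z$ range over the ten standard Killing fields of $\eta$ and the scaling field $S=z^\mu\partial_\mu$. We commute with modified Lie derivatives, as in [18]. Each tensor is given a *degree*: $U$ has degree $0$, each derivative adds $1$, and degrees add in products. For Killing fields, $\mathcal L_Z$ is the Lie derivative. On tensors of degree $j$, $\mathcal L_S$ acts on components as $S+j$. Then each $\mathcal L_Z$ is a derivation which commutes with $\partial$, $\Box$, $D$, and contractions by $\eta$.

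For a word $I=(Z_1,\dots,Z_k)$ we put $\mathcal L^I=\mathcal L_{Z_1}\cdots\mathcal L_{Z_k}$, and $k$ always denotes the length of $I$. The standard vector field inequality (see [17]) reads
$$
q|\partial f|+s|\bar\partial f|\lesssim\sum_{|J|\le1}|\mathcal L^Jf| . \tag{2.3}
$$

## 3. Hypotheses and preliminary results for the Einstein equations

Cauchy data on $\mathbb R^3$ consist of a metric $\bar g$, a second fundamental form $K$, and the value $\phi^0$ and normal derivative $\phi^1$ of the scalar field. For $0<c<1$ let
$$
\Sigma_c=\{x\in\mathbb C^3:\ |\operatorname{Im}x|<c\langle\operatorname{Re}x\rangle\}.
$$

**Hypothesis 3.1 (Analytic, asymptotically flat data).** The data $(\bar g,K,\phi^0,\phi^1)$ are holomorphic in $(\varepsilon,x)\in\{|\varepsilon|<\varepsilon_*\}\times\Sigma_c$ and equal $(\delta,0,0,0)$ at $\varepsilon=0$. For real $(\varepsilon,x)$ they are real and satisfy the constraint equations of (1.1). There is a holomorphic function $M(\varepsilon)=\sum_{n\ge1}M_n\varepsilon^n$ such that, uniformly on this domain,
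$$
\Big|\bar g-\Big(1+\frac{2M}{\langle x\rangle}\Big)\delta\Big|+|\phi^0|\lesssim\langle\operatorname{Re}x\rangle^{-3/2},\qquad |K|+|\phi^1|\lesssim\langle\operatorname{Re}x\rangle^{-5/2}.
$$

We check this hypothesis for the following data in Section 5.5.

**Example 3.2 (Time-symmetric waves).** Let the symmetric tensor $w=O(\langle x\rangle^{-2})$ and the function $\phi_*=O(\langle x\rangle^{-3/2})$ be holomorphic on $\Sigma_c$ and real on $\mathbb R^3$. For instance, they may be polynomials times Gaussians. Set $\hat g=\delta+\varepsilon w$ and
$$
(\bar g,K,\phi^0,\phi^1)=(\chi^4\hat g,\,0,\,\varepsilon\phi_*,\,0).
$$
The constraints reduce to the linear equation
$$
8\Delta_{\hat g}\chi=\big(R(\hat g)-\varepsilon^2|d\phi_*|^2_{\hat g}\big)\chi,\qquad \chi\to1\text{ at infinity}. \tag{3.1}
$$

We write $\Gamma_{\nu\alpha\beta}=\frac12(\partial_\alpha h_{\nu\beta}+\partial_\beta h_{\nu\alpha}-\partial_\nu h_{\alpha\beta})$ and $\Gamma_\nu=g^{\alpha\beta}\Gamma_{\nu\alpha\beta}$. The Ricci tensor satisfies the identity [19]
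$$
R_{\mu\nu}=-\tfrac12g^{\alpha\beta}\partial_\alpha\partial_\beta h_{\mu\nu}+\nabla_{(\mu}\Gamma_{\nu)}+g^{\alpha\beta}g^{\sigma\tau}\big(\partial_\alpha h_{\mu\sigma}\partial_\beta h_{\nu\tau}-\Gamma_{\mu\alpha\sigma}\Gamma_{\nu\beta\tau}\big), \tag{3.2}
$$
where $\nabla_\mu\Gamma_\nu=\partial_\mu\Gamma_\nu-\Gamma^\lambda_{\mu\nu}\Gamma_\lambda$. The quadratic semilinear terms of (1.1) are therefore governed by the bilinear form
$$
Q(\partial U,\partial U')_{\mu\nu}=2\partial_\alpha h_{\mu\sigma}\partial^\alpha h'_\nu{}^\sigma-2\Gamma_{\mu\alpha\sigma}[h]\,\Gamma_\nu{}^{\alpha\sigma}[h']-2\partial_\mu\phi\,\partial_\nu\phi' .
$$

**Lemma 3.3 (Weak null structure, adapted from [16, 17]).** *For $r>0$,*
$$
\begin{aligned}
Q(\partial U,\partial U')={}&-\Big(\tfrac12\langle\Pi\partial_th,\Pi\partial_th'\rangle+2\partial_t\phi\,\partial_t\phi'\Big)\ell\otimes\ell\\
&+O\big((|\bar\partial U|+|Dh|)|\partial U'|+|\partial U|(|\bar\partial U'|+|Dh'|)\big).
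\end{aligned}\tag{3.3}
$$
*Moreover,*
$$
|h^{\alpha\beta}\partial_\alpha\partial_\beta U'|\lesssim|h_{LL}||\partial^2U'|+|h||\bar\partial\partial U'|,\qquad |\partial_r(h_{LL})|\lesssim|Dh|+|\bar\partial h|. \tag{3.4}
$$

*Proof.* See Appendix B. ∎

## 4. Post-Minkowskian scheme in a mass-adapted gauge

The scheme is built in two steps. We first choose a gauge in which the mass does not displace the light cones at infinity, and then expand the reduced equations.

### 4.1. Step 1: gauge and background

With $R=(1+t^2+r^2)^{1/2}$, let
$$
\psi=\frac{\arctan(t+r)-\arctan(t-r)}{\pi r},\qquad \xi=-2\sqrt2\,\frac tR\log R\;dt,\qquad V=\Box\xi,
$$
and
$$
B_{\mu\nu}=2\psi\,e_{\mu\nu}+\partial_\mu\xi_\nu+\partial_\nu\xi_\mu,\qquad B'_{\mu\nu}=\frac2r\,e_{\mu\nu}+\partial_\mu\xi_\nu+\partial_\nu\xi_\mu .
$$
The tensors $B$ and $B'$ have degree $0$, and $V$ has degree $1$. All three are invariant under time reflection.

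The tensor $B'$ is the linearised Schwarzschild field of unit mass after a gauge transformation, and $B$ is a regularisation of it. The function $\psi$ is a smooth solution of $\Box\psi=0$, and $D(e/r)=0$ for $r>0$. Hence
$$
\Box B_{\mu\nu}=\partial_\mu V_\nu+\partial_\nu V_\mu,\qquad DB'=V\quad(r>0). \tag{4.1}
$$

**Lemma 4.1 (Bounds on the background).** *There is $C_0\ge1$ such that, with $c_k=C_0^{k+1}k!$ and for $t\ge0$,*
$$
|\mathcal L^IB|\le c_ks^{-1+\kappa},\qquad|\partial\mathcal L^IB|\le c_ks^{-1}q^{-1+\kappa},\qquad|\mathcal L^IV|\le c_ks^{-2+\kappa},
$$
*and in $\mathcal O$*
$$
|\mathcal L^I(B-B')|\le c_ks^{-1}W^{-1},\qquad|(\mathcal L^IB')_{LL}|\le c_k\,q\,s^{-2+\kappa}.
$$
*On the complex balls $|z-(0,x_0)|<\langle x_0\rangle/C_0$, with $x_0\in\mathbb R^3$, the tensors $B$ and $V$ are holomorphic, and of size $O(\langle x_0\rangle^{-1+\kappa})$ and $O(\langle x_0\rangle^{-2+\kappa})$ respectively.*

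*Proof.* See Appendix B. ∎

We impose the gauge condition $\Gamma_\nu=H_\nu:=M(\varepsilon)V_\nu$, that is,
$$
Dh=MV+Y,\qquad Y_\nu=(\eta^{\alpha\beta}-g^{\alpha\beta})\Gamma_{\nu\alpha\beta}. \tag{4.2}
$$

### 4.2. Step 2: the hierarchy of linear problems

We identify $B$ with the pair $(B,0)$ and set $F=U-MB$. Replacing $\Gamma_\nu$ by $H_\nu$ in (1.1) and (3.2), and using (4.1), gives the reduced system $\Box F=N$, where $N=(N^h,N^\phi)$ and
$$
\begin{aligned}
N^h_{\mu\nu}&=(\eta^{\alpha\beta}-g^{\alpha\beta})\partial_\alpha\partial_\beta h_{\mu\nu}-2\Gamma^\lambda_{\mu\nu}H_\lambda-2\partial_\mu\phi\,\partial_\nu\phi\\
&\quad+2g^{\alpha\beta}g^{\sigma\tau}\big(\partial_\alpha h_{\mu\sigma}\partial_\beta h_{\nu\tau}-\Gamma_{\mu\alpha\sigma}\Gamma_{\nu\beta\tau}\big),\\
N^\phi&=(\eta^{\alpha\beta}-g^{\alpha\beta})\partial_\alpha\partial_\beta\phi+g^{\alpha\beta}H_\alpha\partial_\beta\phi .
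\end{aligned}\tag{4.3}
$$
At $t=0$ we take the lapse $\Lambda=(1-MB_{00})^{1/2}$ and prescribe
$$
g_{00}=-\Lambda^2,\quad g_{0i}=0,\quad g_{ij}=\bar g_{ij},\quad\partial_tg_{ij}=-2\Lambda K_{ij},\quad\phi=\phi^0,\quad\partial_t\phi=\Lambda\phi^1 .
$$
The remaining derivatives $\partial_tg_{0\nu}$ are determined by (4.2).

A subscript $n$ denotes the coefficient of $\varepsilon^n$. The PM coefficients are
$$
U_n=M_nB+F_n,\qquad \Box F_n=N_n, \tag{4.4}
$$
with the Taylor coefficients of the above data as initial conditions. The sources $N_n$ and $Y_n$ involve only orders below $n$, so (4.4) defines smooth real fields on $\mathbb R^4$ recursively.

**Lemma 4.2 (Gauge propagation and initial bounds).** *Assume Hypothesis 3.1. Then $Dh_n=M_nV+Y_n$ on $\mathbb R^4$ for all $n$. After increasing $C_0$, we have $|M_n|\le C_0^n$ and*
$$
|\mathcal L^IF_n|+\langle x\rangle|\partial\mathcal L^IF_n|\le C_0^{n+k}k!\,\langle x\rangle^{-3/2}\qquad\text{for }|t|\le\langle x\rangle/C_0 . \tag{4.5}
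$$

*Proof.* See Appendix B. ∎

## 5. Convergence analysis

We work in $t\ge0$, since the past is obtained by time reflection. We first introduce classes of fields that are stable under products. We then estimate $N_n$ in terms of lower orders, and finally estimate $U_n$ in terms of $N_n$.

### 5.1. Analytic weights and products

Fix $\rho_0=1/(4C_0)$ and set
$$
\rho(t)=\rho_0(1+T^{-2\kappa}),\qquad b_k(t)=\frac{k!}{\rho(t)^k(k+1)^6}.
$$
The radius $\rho$ decreases from $2\rho_0$ to $\rho_0$. Hence $b_k$ is nondecreasing in $t$, and
$$
C_0^kk!\lesssim b_k,\qquad b_{k+1}\lesssim(k+1)b_k .
$$
Further, $\frac{d}{dt}\rho^{-k-1}=2\kappa\rho_0(k+1)T^{-1-2\kappa}\rho^{-k-2}$, which gives
$$
\int_0^t(k+1)(1+t')^{-1-2\kappa}b_k(t')\,dt'\le\frac2\kappa\,b_k(t). \tag{5.1}
$$
This is the inequality that absorbs the loss of one derivative.

**Definition 5.1 (Weighted classes).** Let $\sigma>0$ be a weight, $a\ge0$, and $j\in\{0,1\}$. A family of fields $X=(X^I)$, indexed by words, belongs to $\mathcal C_j(\sigma,a)$ if for all $I$ and $t\ge0$
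$$
|X^I|\le a\,\sigma P\,(k+1)^4b_k,\qquad\|X^I/\sigma\|\le a\,T^\kappa(k+1)^jb_k .
$$

The classes increase with $\sigma$, $a$, and $j$. We write $f$, $\partial f$, $f_{LL}$ for the families $\mathcal L^If$, $\partial\mathcal L^If$, $(\mathcal L^If)_{LL}$, and similarly for other operations. The Leibniz rule produces the families
$$
(X_1*\dots*X_l)^I=\sum|X_1^{I_1}|\cdots|X_l^{I_l}|,
$$
where the sum runs over all ways of distributing the letters of $I$ among $l$ subwords.

**Lemma 5.2 (Products).** *If $X_i\in\mathcal C_j(\sigma_i,a_i)$ for $1\le i\le l$, then*
$$
X_1*\dots*X_l\in\mathcal C_j\big(\sigma_1\cdots\sigma_lP^{l-1},\ l^72^la_1\cdots a_l\big).
$$
*The same holds if $P$ is replaced, here and in Definition 5.1, by any positive function.*

*Proof.* There are $k!/(k_1!\cdots k_l!)$ distributions with lengths $k_1,\dots,k_l$, and
$$
\frac{k!}{k_1!\cdots k_l!}\,b_{k_1}\cdots b_{k_l}=k!\rho^{-k}\prod_i(k_i+1)^{-6}.
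$$
In each term choose $i$ with $k_i$ maximal, so that $k_i+1\ge(k+1)/l$. Estimate that factor in $L^2$ or pointwise, according to the bound sought. This replaces $k_i$ by $k$ at a cost of at most $l^6$.

Estimate the other factors pointwise. Each contributes a sum $\sum_{k'\ge0}(k'+1)^{-2}\le2$. There are $l$ choices of $i$, which gives the constant. ∎

### 5.2. Bounds on the source terms

Our induction concerns the following four properties of $U_n$, with a constant $a_n$.

- **(E1)** $U_n\in\mathcal C_0(q,a_n)$ and $\partial U_n\in\mathcal C_0(1,a_n)$.
- **(E2)** $\bar\partial U_n,\ M_nV\in\mathcal C_1(q/s,a_n)$, $\ \partial^2U_n\in\mathcal C_1(1/q,a_n)$, and $\bar\partial\partial U_n\in\mathcal C_1(1/s,a_n)$.
- **(E3)** $(h_n)_{LL}\in\mathcal C_1(q\theta,a_n)$.
- **(E4)** $|\Pi\partial_t\mathcal L^IU_n|\le a_nP(q/s)^\kappa(k+1)^4b_k$ for all $I$.

**Lemma 5.3 (Source estimates).** *Assume Hypothesis 3.1. There is an absolute constant $C_2$ with the following property. Suppose that (E1)–(E4) hold at all orders below $n$, and let*
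$$
S_n=\sum_{l\ge2}C_2^l\sum_{n_1+\dots+n_l=n}a_{n_1}\cdots a_{n_l}\qquad(n_i\ge1).
$$
*Then $Y_n\in\mathcal C_0(qP,S_n)$, and*
$$
\|W\mathcal L^IN_n\|\le S_n\big(T^{-1+\kappa}+(k+1)T^{-1-2\kappa}\big)b_k, \tag{5.2}
$$
$$
|\mathcal L^IN_n|\le S_nP^2(k+1)^4b_k,\qquad|\Pi\mathcal L^IN_n|\le S_nP^2\theta\,(k+1)^4b_k. \tag{5.3}
$$

*Proof.* Expand $g^{-1}$ in its Neumann series. The parts of $Y$ and $N$ with $l$ factors are multilinear maps of norm at most $C^l$, built from contractions by $\eta$. Hence $\mathcal L^I$ distributes over their factors. We suppress the orders $n_1,\dots,n_l$ of the factors, over which all products below are summed.

The family $Y_n$ is bounded by products $U*\dots*U*\partial U$ with at least one factor $U$. By (E1) and Lemma 5.2, each has weight $(qP)^{l-1}\le qP$. This proves the first claim.

For $N_n$, apply (3.3) and the first part of (3.4) to each quadratic term of the Leibniz expansion. Then use Lemma 4.2 to substitute $D\mathcal L^Jh_{n'}=M_{n'}\mathcal L^JV+\mathcal L^JY_{n'}$ at the lower orders $n'$. This splits $\mathcal L^IN_n$ into two parts.

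The first part is a multiple of $\ell\otimes\ell$, so it is annihilated by $\Pi$. It is bounded by a constant times $\Pi\partial_tU*\Pi\partial_tU$.

The second part is bounded by the following products, where $U^{*i}$ stands for $i$ factors $U$. Their weights follow from (E1)–(E3) and Lemma 5.2.

| Product | Weight |
|---|---|
| $\bar\partial U*\partial U$ and $U*\bar\partial\partial U$ | $P\,q/s$ |
| $h_{LL}*\partial^2U$ | $P\theta$ |
| $MV*U^{*i}*\partial U$, $i\ge0$ | $P\,(q/s)(qP)^i$ |
| $U^{*i}*\partial U*\partial U$ and $U^{*(i+1)}*\partial^2U$, $i\ge1$ | $P\,(qP)^i$ |

By (2.2), every weight in the table is at most $P\theta$. For large $C_2$ the second part therefore lies in $\mathcal C_1(P\theta,S_n/2)$. Since $WP\theta\le T^{-1-3\kappa}$, it contributes the second term of (5.2).

For the first part, apply Lemma 5.2 with $P(q/s)^\kappa$ in place of $P$, with $\sigma_i=1$, and with $j=0$. This is allowed by (E4) and (E1). Since $WP(q/s)^\kappa\le T^{-1}$, we obtain the first term of (5.2). The pointwise bounds on the two parts give (5.3). ∎

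### 5.3. Bounds on the $n$th coefficient

**Theorem 5.4 (Bounds on $U_n$).** *Assume Hypothesis 3.1. There is $C_1$ such that (E1)–(E4) hold for all $n\ge1$, with constants defined recursively by*
$$
a_n=C_1(C_0^n+S_n). \tag{5.4}
$$

*Proof.* Assume the claim below order $n$, and note that $S_1=0$. Put $A=C_0^n+S_n$ and $f^I=\mathcal L^IF_n$, so that $\Box f^I=\mathcal L^IN_n$. It suffices to prove (E1)–(E4) with a constant $\lesssim A$. By (4.5), at each fixed time $f^I=O(r^{-3/2})$ and $\partial f^I=O(r^{-5/2})$ as $r\to\infty$, locally uniformly in $t$. This justifies the integrations by parts below.

*Step 1: weighted energy.* The weight $W$ is a nondecreasing function of $r-t$. Multiplying the equation by $W^2\partial_tf^I$ therefore gives
$$
\|W\partial f^I\|(t)\le\|W\partial f^I\|(0)+\int_0^t\|W\mathcal L^IN_n\|\,dt'.
$$
The initial term is $\lesssim C_0^nb_k$ by (4.5). Using (5.2), the monotonicity of $b_k$, and (5.1), we obtain
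$$
\|W\partial f^I\|\lesssim AT^\kappa b_k. \tag{5.5}
$$

*Step 2: properties (E1) and (E2).* Let $\zeta=q^{-1}$ for $r\le t$ and $\zeta=q^{1/2}$ for $r\ge t$. This function is continuous and increasing in $r$, with $\zeta'\gtrsim q^{-2}$ and $\zeta^2/\zeta'\le2W^2$. For $f=f^I$,
$$
\int_0^\infty\zeta'|f|^2r^2dr\le\int_0^\infty(r^2\zeta)'|f|^2dr\le2\int_0^\infty\zeta|f||\partial_rf|\,r^2dr .
$$
The Cauchy–Schwarz inequality and (5.5) give
$$
\|f^I/q\|\lesssim AT^\kappa b_k. \tag{5.6}
$$
Integrating $\partial_rf^I$ from infinity, and using $\int_r^\infty W^{-2}dr'\lesssim qW^{-2}$, we also find
$$
r\|f^I\|_\omega\lesssim AT^\kappa q^{1/2}W^{-1}b_k. \tag{5.7}
$$
We claim that everywhere in $t\ge0$
$$
|f^I|\lesssim A\,qP\,(k+1)^2b_k. \tag{5.8}
$$
In $\mathcal O$ this follows from (5.7) and the embedding $H^2(S^2)\subset L^\infty(S^2)$, which costs two rotations. Outside $\mathcal O$ we use the scaled Sobolev inequality on the ball $r\le3T/4$, where $q\asymp T$. With (2.3) and (5.6), it gives
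$$
|f^I|\lesssim T^{-1/2}\sum_{|J|\le2}\|q^{-1}\mathcal L^Jf^I\|\lesssim AT^{-1/2+\kappa}(k+1)^2b_k ,
$$
and $T^{-1/2+\kappa}\asymp qP$ there.

By Lemma 4.1 and the bound $\|s^{-1+\kappa}q^{-1}\|\lesssim T^\kappa$, the family $M_n\mathcal L^IB$ also satisfies (5.6), (5.8), and (5.5) without the weight $W$. Hence so does $\mathcal L^IU_n$. Lemma 4.1 also gives the assertion on $M_nV$.

The remaining assertions of (E1) and (E2) follow by applying (2.3) once or twice. Each application costs one factor $k+1$.

*Step 3: property (E3).* Outside $\mathcal O$ we have $\theta\asymp1$, and (E3) follows from (E1). In $\mathcal O$ put
$$
\Phi=\mathcal L^I(h_n-M_nB').
$$
By Lemma 4.2 and (4.1), $D\Phi=\mathcal L^IY_n$. The tensor $\Phi$ is the metric part of $f^I$ plus $M_n\mathcal L^I(B-B')$. So (2.3), (5.7), and Lemma 4.1 give
$$
\|\bar\partial\Phi\|_\omega\lesssim AT^\kappa s^{-2}q^{1/2}W^{-1}(k+1)b_k .
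$$
We integrate the second inequality of (3.4) from infinity at fixed $t$. For the tangential term, splitting the integral at $r'=t$ gives
$$
T^\kappa\int_r^\infty s^{-2}q^{1/2}W^{-1}dr'\lesssim T^\kappa\big(s^{-5/4}+s^{-2}m^3\big)\lesssim qP\theta^2 .
$$
For the gauge term, Lemma 5.3 and the Cauchy–Schwarz inequality give
$$
\int_r^\infty\|\mathcal L^IY_n\|_\omega\,dr'\le S_nT^\kappa b_k\Big(\int_r^\infty\frac{(qP)^2}{r'^2}dr'\Big)^{1/2}\lesssim S_nT^\kappa s^{-3/2+\kappa}m\,b_k\lesssim S_n\,qP\theta^2b_k .
$$
The bound on $(\mathcal L^IB')_{LL}$ in Lemma 4.1 is also $\lesssim qP\theta^2b_k$. Therefore
$$
\|(\mathcal L^Ih_n)_{LL}\|_\omega\lesssim A\,qP\theta^2(k+1)b_k\qquad\text{in }\mathcal O. \tag{5.9}
$$
Rotations commute with $L$, so the Sobolev embedding on $S^2$ yields the pointwise part of (E3). The $L^2$ part follows from (5.9) and
$$
\int_0^\infty P^2\theta^2r^2dr\lesssim T^{2\kappa-1/4}\int_0^tq^{-3/4}dr+\int_t^\infty s^{2\kappa}q^{-2}dr\lesssim T^{2\kappa}.
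$$

*Step 4: property (E4).* Note that $P(q/s)^\kappa=s^{-1}mq^{-1+\kappa}$. The background satisfies (E4) by Lemma 4.1. Outside $\mathcal O$ we have $q\asymp s$, and (E4) follows from (E1).

In $\mathcal O$, the matrix of $\Pi$ depends only on $\omega$, so that componentwise
$$
L\big(\Pi\underline L(rf^I)\big)=-r\,\Pi\mathcal L^IN_n+r^{-1}\Pi\Delta_{S^2}f^I. \tag{5.10}
$$
Follow the outgoing ray backwards until it meets $t=0$ or $r=T/2$. Along the ray $q$ and $m$ are constant. At its starting point $s\asymp q$, so (5.8) and (2.3) give there
$$
|\underline L(rf^I)|\lesssim A\,mq^{-1+\kappa}(k+1)^3b_k .
$$
By (5.3) and (5.8), the right-hand side of (5.10) is at most a constant times
$$
A\big(s^{-1-2\kappa}m^2q^{-2+4\kappa}+s^{-2+\kappa}m\big)(k+1)^4b_k. \tag{5.11}
$$
The bracket has integral $\lesssim m^2q^{-2+2\kappa}+mq^{-1+\kappa}\lesssim mq^{-1+\kappa}$ over $s\ge q$. Since $b_k$ is nondecreasing in time, we conclude that
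$$
|\Pi\underline L(rf^I)|\lesssim A\,mq^{-1+\kappa}(k+1)^4b_k .
$$
Finally,
$$
2r\partial_tf^I=\underline L(rf^I)+f^I+rLf^I, \tag{5.12}
$$
and the last two terms obey the same bound by (5.8) and (2.3). This proves (E4) and closes the induction. ∎

### 5.4. Convergence of the post-Minkowskian series

The *radiation fields* of $U$ at future and past null infinity are
$$
\mathcal N^\pm[U](u,\omega)=\lim_{r\to\infty}r\,\Pi\partial_tU\big(\pm(u+r),r\omega\big),\qquad (u,\omega)\in\mathbb R\times S^2 .
$$
Their metric parts $\mathcal N^\pm_h$ are the news tensors (compare [15]). In geometric units the radiated energies are
$$
\mathcal E^\pm=\frac1{32\pi}\int_{\mathbb R\times S^2}\big(\langle\mathcal N_h^\pm,\mathcal N_h^\pm\rangle+4(\mathcal N_\phi^\pm)^2\big)\,du\,d\omega .
$$

**Theorem 5.5 (Global convergence).** *Assume Hypothesis 3.1, and let $U_n$ be the PM coefficients (4.4). There exist $\varepsilon_0,C>0$ such that the following statements hold.*

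1. *For all $n\ge1$, all words $I$, and all $(t,x)\in\mathbb R^4$,*
$$
|\mathcal L^IU_n|\le C^{k+1}k!\;\varepsilon_0^{-n}\,(1+|t|+r)^{-9/10}.
$$
*Hence, for complex $|\varepsilon|<\varepsilon_0$, the series (1.2) converges absolutely and uniformly on $\mathbb R^4$ together with each derivative.*

2. *For real $|\varepsilon|<\varepsilon_0$, its sum is a causally geodesically complete solution of (1.1), and is the maximal globally hyperbolic development of the data.*

3. *The radiation fields of the coefficients exist and satisfy*
$$
|\mathcal N^\pm[U_n]|\le C\varepsilon_0^{-n}(1+|u|)^{-9/10}.
$$
*For $|\varepsilon|<\varepsilon_0$ we have $\mathcal N^\pm[U]=\sum_n\varepsilon^n\mathcal N^\pm[U_n]$, and $\mathcal E^\pm$ are convergent power series in $\varepsilon$.*

*Proof. Step 1: majorant.* By (5.4), the formal series $a(\varepsilon)=\sum_na_n\varepsilon^n$ solves
$$
a=C_1\Big(\frac{C_0\varepsilon}{1-C_0\varepsilon}+\frac{(C_2a)^2}{1-C_2a}\Big),\qquad a(0)=0 .
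$$
By the implicit function theorem this equation has a holomorphic solution near $\varepsilon=0$, whose Taylor coefficients obey the same recursion. So $a(\varepsilon)$ converges near $0$, and we can choose $\varepsilon_0$ with $a(\varepsilon_0)$ as small as we wish. In particular $a_n\le\varepsilon_0^{-n}$.

*Step 2: improved decay.* We use the positivity of the fundamental solution, as in [13]. Let $a'=a_nk!\rho_0^{-k}$. By (5.3),
$$
|\Box f^I|\lesssim a's^{-2+2\kappa}q^{-1}.
$$
The mean of a radial function $\Theta$ over the sphere $|y-x|=\tau$ is $(2r\tau)^{-1}\int_{|r-\tau|}^{r+\tau}\lambda\Theta(\lambda)\,d\lambda$. With this identity, Kirchhoff's formula and (4.5) bound the free part of $f^I$ by $Ca's^{-1}$. In null coordinates $(u',v')$, the Duhamel part is bounded by
$$
\frac{Ca'}r\int_{|t-r|}^{t+r}(1+v')^{-1+2\kappa}\int_{-v'}^{v'}\frac{du'}{1+|u'|}\,dv'\lesssim a's^{-1+3\kappa}.
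$$
Since $3\kappa<1/10$, statement 1 follows from this bound and Lemma 4.1.

*Step 3: radiation fields.* Repeat Step 4 of the proof of Theorem 5.4 with $I$ empty, now bounding $F_n$ and its first two vector field derivatives by Step 2 above. The starting value and the angular term contribute $O(a_nq^{-1+3\kappa})$. The source contributes $O(a_nm^2q^{-2+2\kappa})$, and $m^2\le q$. Hence
$$
r|\Pi\partial_tU_n|\lesssim a_nq^{-9/10}\qquad\text{in }\mathcal O .
$$
The bound (5.11) is integrable along each ray, and the last two terms of (5.12) tend to zero. So $\mathcal N^+[F_n]$ exists. The field $\mathcal N^+[B]$ exists by the explicit formula for $\psi$. Statement 3 follows by dominated convergence, since $(1+|u|)^{-9/5}$ is integrable.

*Step 4: the sum.* For $|\varepsilon|<\varepsilon_0$ the tensor $h$ is uniformly small, and all series in (4.2) and (4.3) converge absolutely. Thus $U$ solves the reduced system and the gauge condition, and hence solves (1.1) with the given data.

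Let $\varepsilon$ be real. The metric is uniformly close to $\eta$, so the slices of constant $t$ are Cauchy hypersurfaces. By statement 1, (2.3), and (4.2),
$$
|h|\lesssim s^{-9/10},\qquad|\partial h|\lesssim s^{-9/10}q^{-1},\qquad|\bar\partial h|+|Dh|\lesssim s^{-9/5}. \tag{5.13}
$$
Lemma B.1 shows that these bounds imply future causal completeness, and the past is symmetric. A timelike geodesically complete spacetime is inextendible, so the development is maximal. ∎

### 5.5. An example of applying Theorem 5.5

**Example 5.6 (Example 3.2, continued).** We check Hypothesis 3.1. Write
$$
\chi=1+\frac{M}{2\langle x\rangle}+\chi_1 .
$$
The Newtonian potential of a function of size $O(\langle x\rangle^{-7/2})$ is a multiple of $\langle x\rangle^{-1}$ plus $O(\langle x\rangle^{-3/2})$. With Schauder estimates, this shows that $(M,\chi_1)\mapsto\Delta\chi$ is an isomorphism from $\mathbb C\times C^{2,1/2}_{-3/2}$ onto $C^{0,1/2}_{-7/2}$. Here subscripts denote decay rates in weighted Hölder spaces.

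Equation (3.1) is an $O(\varepsilon)$ holomorphic perturbation of this isomorphism, with source $O(\varepsilon\langle x\rangle^{-4})$. A Neumann series gives a solution $(M,\chi_1)$ which is holomorphic in $\varepsilon$, real for real $\varepsilon$, and zero at $\varepsilon=0$.

We now use interior analytic regularity [20]: a bounded solution of a linear elliptic equation with holomorphic coefficients and source extends holomorphically to a smaller complex ball. The radius and the bound depend only on the ellipticity constant and on the bounds for the coefficients, the source, and the solution. Apply this to $\langle x_0\rangle^{3/2}\chi_1$ on balls of radius comparable to $\langle x_0\rangle$, rescaled to unit size. It follows that $\chi_1=O(\langle x\rangle^{-3/2})$ on some $\Sigma_{c'}$, jointly holomorphically in $(\varepsilon,x)$. Thus Hypothesis 3.1 holds.

Taking $\phi_*=0$ gives convergent expansions for vacuum gravitational waves with arbitrary profile $w$.

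Taking $w=0$ gives data invariant under $(\varepsilon,\phi)\mapsto(-\varepsilon,-\phi)$. Then $g$ and $\varphi=\phi/\varepsilon$ are even in $\varepsilon$. With $\varepsilon^2=8\pi G$, they solve
$$
\operatorname{Ric}(g)=8\pi G\,d\varphi\otimes d\varphi,\qquad \Box_g\varphi=0,
$$
with initial profile $\varphi=\phi_*$. For every such profile, of any size, the expansion in Newton's constant $G$ therefore has a positive radius of convergence, uniform over the whole spacetime.

## 6. Considerations on the gauge and on other sources

The following comments explain the role of the hypotheses and are not used in the proofs.

In plain harmonic gauge, $h_{LL}$ behaves like $4M/r$ near the light cone. The factor $\theta$ in (E3) is then lost, and the derivative loss in (5.2) is no longer integrable. This reflects the growing powers of $\log r$ found in harmonic PM expansions [4]. The one-form $\xi$ is normalised to cancel this term, and the gauge condition transports the cancellation inwards from spatial infinity.

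Analyticity of the data enters through (5.1), and our argument gives no convergence for data that are merely smooth. It also does not cover point masses or black holes, so the convergence of the two-body PM series [24] is not settled here. We have not estimated $\varepsilon_0$ numerically.

## 7. Conclusions

We have shown that, for analytic asymptotically flat data, the PM expansion in a mass-adapted harmonic gauge converges geometrically to the maximal development. The radius of convergence is uniform in space and time, and is also valid for the radiation fields and the radiated energy.

The argument uses only linear estimates on Minkowski space and an integrable loss of analyticity. It seems possible to extend it to other massless matter fields with the same weak null structure. Massive sources, for which the scaling field is unavailable, would need further ideas.

## Appendix A. Cauchy estimates for Lie derivatives

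Let $\mathcal G_c$ be the set of maps $\gamma z=\lambda Az+b$, with $A$ a complex Lorentz matrix and $|\lambda-1|+|A-1|+|b|<c$. For a covariant tensor $f$ of degree $j$, put
$$
(\gamma^*f)(z)=\lambda^jf(\gamma z)(A\,\cdot,\dots,A\,\cdot).
$$

**Lemma A.1 (Cauchy estimate).** *Fix $z$ and a linear functional $E$ on tensors at $z$. Suppose that $f$ is holomorphic near $\mathcal G_cz$, and that $|E(\gamma^*f(z))|\le1$ for all $\gamma\in\mathcal G_c$. Then $|E(\mathcal L^If(z))|\le C^kk!$, where $C$ depends only on $c$.*

*Proof.* Let $\gamma(\tau)$ be the composition of the flows of $Z_1,\dots,Z_k$ for complex times $\tau_1,\dots,\tau_k$, ordered so that
$$
\mathcal L^If=\partial_{\tau_1}\cdots\partial_{\tau_k}\gamma(\tau)^*f\big|_{\tau=0}.
$$
There is $c'>0$, depending only on $c$, such that $\gamma(\tau)\in\mathcal G_c$ whenever all $|\tau_i|\le c'/k$. Cauchy's inequality on this polydisc gives the bound $(k/c')^k\le(3/c')^kk!$. ∎

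## Appendix B. Further proofs

**Proof of Lemma 3.3.** Let $p=\partial_th$ and
$$
\mathsf d(p)_\nu=\ell^\mu p_{\mu\nu}-\tfrac12\ell_\nu\operatorname{tr}p .
$$
By (2.1), $|\mathsf d(p)|\lesssim|Dh|+|\bar\partial h|$. Take a null frame $(L,\underline L,e_1,e_2)$. Since $\ell^\mu=-L^\mu$, the components of $\mathsf d(p)$ along $L$, $e_A$, and $\underline L$ are $-p_{LL}$, $-p_{LA}$, and $-\operatorname{tr}\Pi p$. The first of these gives the second inequality in (3.4). The first inequality in (3.4) follows by applying (2.1) twice.

To prove (3.3) we may, up to the stated error, replace $\partial U$ by $\ell\otimes\partial_tU$ and assume $\mathsf d(p)=0$. We do the same for $U'$. The first term of $Q$ then vanishes because $\ell$ is null. Writing $v_\mu=\ell^\alpha p_{\alpha\mu}$, the second term is computed from
$$
4\Gamma_{\mu\alpha\sigma}\Gamma'_\nu{}^{\alpha\sigma}=2v_\mu v'_\nu-2\ell_\nu p_{\mu\sigma}v'^\sigma-2\ell_\mu p'_{\nu\sigma}v^\sigma+\ell_\mu\ell_\nu\,p_{\alpha\sigma}p'^{\alpha\sigma}.
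$$
Since $v=\frac12(\operatorname{tr}p)\ell$ and $v'=\frac12(\operatorname{tr}p')\ell$, this equals
$$
\ell_\mu\ell_\nu\big(p_{\alpha\sigma}p'^{\alpha\sigma}-\tfrac12\operatorname{tr}p\operatorname{tr}p'\big).
$$
In the null frame, $p_{\alpha\sigma}p'^{\alpha\sigma}=\frac12p_{L\underline L}p'_{L\underline L}+\langle\Pi p,\Pi p'\rangle$ and $\operatorname{tr}p=-p_{L\underline L}$. The bracket is therefore $\langle\Pi p,\Pi p'\rangle$, which proves (3.3). ∎

**Proof of Lemma 4.1.** By Lemma A.1, it suffices to bound $\gamma^*$ of each tensor for $\gamma\in\mathcal G_c$ with $c$ small. Let $z'=\gamma z=(t',x')$, so that $|z'-z|\lesssim cs$.

*Step 1: the one-form $\xi$.* On a complex ball about $z$ of radius a small multiple of $s$, we have $R^2=R(z)^2(1+\text{small})$. So $\xi$ is holomorphic and $O(s^\kappa)$ there. Hence $\partial^j\xi(z')=O(s^{-j+\kappa})$ for $j\le2$.

*Step 2: the function $\psi$.* In $\mathcal O$, the root $r'=(x'\cdot x')^{1/2}$ equals $r+O(cs)$. Also $t'^2-r'^2=\lambda^2(t^2-r^2)+O(cs)$. Dividing by $t'+r'$ gives
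$$
t'+r'=t+r+O(cs),\qquad t'-r'=t-r+O(cq). \tag{B.1}
$$
Both numbers lie in a region $\{y:|\operatorname{Im}y|\lesssim c(1+|\operatorname{Re}y|)\}$, where $\arctan$ is holomorphic and bounded. So $\psi(z')=O(s^{-1})$. For $r\ge t$, the asymptotics of $\arctan$ give $\psi(z')-1/r'=O(s^{-1}q^{-1})$. This yields the bound on $B-B'$.

Outside $\mathcal O$ we use
$$
\psi(z')=\frac1\pi\int_{-1}^1\frac{d\tau}{1+(t'+\tau r')^2},
$$
which is even in $r'$ and hence holomorphic in $z'$. One choice of root satisfies $r'=r+O(\sqrt c\,s)$, and $1+(t+\tau r)^2\gtrsim s^2$. So $\psi(z')=O(s^{-2})$.

These estimates give the bounds on $B$ and $V$. The bound on $\partial B$ follows by applying (2.3) to $\psi e$, and Step 1 to $\xi$. The same two formulas for $\psi$, used for $|x_0|\ge1$ and $|x_0|\le1$ respectively, give the claim on complex balls.

*Step 3: the $LL$ component.* We have $S(t/R)=t/R^3$ and $S\log R=1-R^{-2}$. Hence, for $z\in\mathcal O$,
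$$
B'(z')(z',z')=\frac{2(t'^2+r'^2)}{r'}-\frac{4\sqrt2\,t'^2}{(t'^2+r'^2)^{1/2}}+O(1).
$$
The explicit part is homogeneous of degree one and vanishes at $t'=r'$. By (B.1) it is $O(q)$.

Since $\lambda Az=z'-b$ and $B'(z')=O(s^{-1+\kappa})$, we obtain $(\gamma^*B')(z)(z,z)=O(qs^\kappa)$. Substituting $z=rL+(t-r)\partial_t$ gives
$$
r^2(\gamma^*B')_{LL}=O(qs^\kappa),
$$
and Lemma A.1 concludes the proof. ∎

**Proof of Lemma 4.2.** The bound on $M_n$ is Cauchy's inequality.

*Step 1: Cauchy data for $F$.* At $t=0$ we have
$$
B_{0i}=0,\qquad B_{ij}=2\psi\delta_{ij},\qquad \partial_t\psi=0,\qquad \psi=\langle x\rangle^{-1}+O(\langle x\rangle^{-2}).
$$
Thus $F_{0\nu}=0$ there. By Hypothesis 3.1 and the Schwarz lemma, on a smaller cone $F=O(\varepsilon\langle x\rangle^{-3/2})$. Its spatial derivatives, $\partial_tF_{ij}$, and $\partial_t\phi$ are $O(\varepsilon\langle x\rangle^{-5/2})$.

Further, $V-DB=4\partial_t\psi\,dt$ vanishes at $t=0$, so there (4.2) reads $DF=Y$. This is a linear system for $\partial_tF_{0\nu}$, whose matrix is $\operatorname{diag}(-\frac12,-1,-1,-1)+O(\varepsilon)$. Its right-hand side is $O(\varepsilon\langle x\rangle^{-5/2})$, because $3-2\kappa>5/2$. So $\partial_tF_{0\nu}$ is holomorphic and obeys the same bound.

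*Step 2: local solution.* Fix $x_0\in\mathbb R^3$, let $R_0=\langle x_0\rangle$, and put
$$
\tilde F(z)=R_0^{3/2}F\big((0,x_0)+R_0z\big).
$$
By Lemma 4.1, $B$ and $R_0V$ are $O(R_0^{-1+\kappa})$ on a fixed complex ball in the rescaled variables. The source $N$ is at least quadratic in $(U,H)$, and $3/2<2-2\kappa$. Hence $\tilde F$ solves a quasilinear system, solvable for $\partial_t^2\tilde F$, whose coefficients and data are holomorphic and bounded uniformly in $x_0$.

We apply the Cauchy–Kovalevskaya theorem with $\varepsilon$ as an additional variable. In its proof by majorants, the radius and the bound of the solution depend only on those of the coefficients and data. We thus obtain a bounded holomorphic solution on a polydisc in $(z,\varepsilon)$ which is independent of $x_0$.

Its Taylor coefficients in $\varepsilon$ solve the rescaled hierarchy (4.4). By finite speed of propagation they agree with the rescaled $F_n$ on a smaller real ball. Cauchy's inequality in $\varepsilon$ and Lemma A.1 give (4.5).

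*Step 3: gauge propagation.* Let $\mathcal Z_\nu=\Gamma_\nu-H_\nu$, regarded as a formal series in $\varepsilon$ with smooth coefficients. The reduced system states that
$$
R_{\mu\nu}-\nabla_{(\mu}\mathcal Z_{\nu)}=\partial_\mu\phi\,\partial_\nu\phi,\qquad\Box_g\phi=-g^{\alpha\beta}\mathcal Z_\alpha\partial_\beta\phi .
$$
By the contracted Bianchi identity, $\mathcal Z$ solves a linear homogeneous wave equation whose $\varepsilon^0$ part is $\Box$. By construction $\mathcal Z=0$ at $t=0$, and the constraint equations then give $\partial_t\mathcal Z=0$ there.

A lowest nonzero coefficient of $\mathcal Z$ would therefore solve the flat wave equation with zero data, which is impossible. So $\mathcal Z=0$, which is (4.2) at every order. ∎

**Lemma B.1 (Completeness, compare [16]).** *If $h$ is real, uniformly small, and satisfies (5.13), then $\eta+h$ is future causally geodesically complete.*

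*Proof.* Parametrise a causal geodesic by $t$, with bounded velocity $v=(1,\dot x)$. Let $\tau$ be an affine parameter. The energy $E=-g(\partial_t,dz/d\tau)$ is comparable to $dt/d\tau$, and the geodesic equation gives
$$
\Big|\frac{d}{dt}\log E\Big|\lesssim|p(v,v)|,\qquad p=\partial_th .
$$
It suffices to show that $\int^\infty|p(v,v)|\,dt<\infty$, since then $dt/d\tau$ is bounded and $\tau\to\infty$.

Let $u=t-r$, and write $v=L+v_1$. For almost every $t$ with $r>0$ we have $\ell(v_1)=\dot u$, and causality gives $|v_1|^2\le2\dot u+C|h|$. In particular $\dot u+C|h|\ge0$. With the notation of the proof of Lemma 3.3, $p(L,\cdot)=-\mathsf d(p)-\frac12(\operatorname{tr}p)\ell$. Hence
$$
|p(v,v)|\lesssim|\mathsf d(p)|+|p|(\dot u+C|h|)\lesssim T^{-9/5}+T^{-1/2}(1+|u|)^{-7/5}\big(\dot u+CT^{-9/10}\big).
$$
The resulting bound also holds almost everywhere on the set where $r=0$, because $\dot u=1$ there.

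The terms without $\dot u$ are integrable. The function $(1+|u|)^{-7/5}$ has a bounded primitive, so one integration by parts against $T^{-1/2}$ bounds the remaining term. ∎

## References

[1] S. Alinhac and G. Métivier, *Propagation de l'analyticité des solutions de systèmes hyperboliques non-linéaires*, Invent. Math. 75 (1984), 189–204.

[2] D. Avitabile, F. Cavallini, S. Dubinkina, and G. J. Lord, *Stochastic collocation schemes for neural field equations with random data*, arXiv:2505.16443.

[3] J. Bedrossian, N. Masmoudi, and C. Mouhot, *Landau damping: paraproducts and Gevrey regularity*, Ann. PDE 2 (2016), 4.

[4] L. Blanchet, *Radiative gravitational fields in general relativity II. Asymptotic behaviour at future null infinity*, Proc. R. Soc. Lond. A 409 (1987), 383–399.

[5] L. Blanchet, *Gravitational radiation from post-Newtonian sources and inspiralling compact binaries*, Living Rev. Relativ. 17 (2014), 2.

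[6] X. Chen and K. Lee, *Iterative solution of the Reissner–Nordström metric to all orders*, arXiv:2612.02920.

[7] D. Christodoulou and S. Klainerman, *The Global Nonlinear Stability of the Minkowski Space*, Princeton University Press, 1993.

[8] P. H. Damgaard and K. Lee, *Schwarzschild black hole from perturbation theory to all orders*, Phys. Rev. Lett. 132 (2024), 251603.

[9] P. H. Damgaard and L. Planté, *A note on a high-energy limit of gravitational perturbation theory*, arXiv:2608.19941.

[10] T. Damour and B. Schmidt, *Reliability of perturbation theory in general relativity*, J. Math. Phys. 31 (1990), 2441–2453.

[11] H. Friedrich, *On the hyperbolicity of Einstein's and other gauge field equations*, Comm. Math. Phys. 100 (1985), 525–543.

[12] P. Hintz and A. Vasy, *Stability of Minkowski space and polyhomogeneity of the metric*, Ann. PDE 6 (2020), 2.

[13] F. John, *Blow-up of solutions of nonlinear wave equations in three space dimensions*, Manuscripta Math. 28 (1979), 235–268.

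[14] S. Kuksin and N. Nadirashvili, *Analyticity of solutions for quasilinear wave equations and other quasilinear systems*, arXiv:1205.5926.

[15] H. Lindblad, *On the asymptotic behavior of solutions to the Einstein vacuum equations in wave coordinates*, Comm. Math. Phys. 353 (2017), 135–184.

[16] H. Lindblad and I. Rodnianski, *Global existence for the Einstein vacuum equations in wave coordinates*, Comm. Math. Phys. 256 (2005), 43–110.

[17] H. Lindblad and I. Rodnianski, *The global stability of Minkowski space-time in harmonic gauge*, Ann. of Math. 171 (2010), 1401–1477.

[18] H. Lindblad and M. Taylor, *Global stability of Minkowski space for the Einstein–Vlasov system in the harmonic gauge*, Arch. Ration. Mech. Anal. 235 (2020), 517–633.

[19] L. Lindblom, M. A. Scheel, L. E. Kidder, R. Owen, and O. Rinne, *A new generalized harmonic evolution system*, Class. Quantum Grav. 23 (2006), S447–S462.

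[20] C. B. Morrey and L. Nirenberg, *On the analyticity of the solutions of linear elliptic systems of partial differential equations*, Comm. Pure Appl. Math. 10 (1957), 271–290.

[21] T. Nishida, *A note on a theorem of Nirenberg*, J. Differential Geom. 12 (1977), 629–633.

[22] A. Nützi, *Perturbations of Minkowski spacetime with regular conformal compactification*, arXiv:2510.01964.

[23] A. D. Rendall, *Convergent and divergent perturbation series and the post-Minkowskian approximation scheme*, Class. Quantum Grav. 7 (1990), 803–812.

[24] P. Vanhove, *From scattering amplitudes to geometry: periods and Feynman integrals in classical gravity*, arXiv:2612.06116.
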